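\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\g}{\gamma}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The mean square of the gaps between zeros]{The mean square of the gaps between zeros of the Riemann zeta-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In units of the average spacing, the gaps between consecutive zeros of the Riemann zeta-function are conjectured to have mean square $1.1799\ldots$. Assuming the Riemann Hypothesis, we show that the mean square eventually lies between $1.042$ and $1.3992$. The upper bound replaces Fujii's constant $9$, and shows that the gaps have less than two fifths of the variance they would have in a Poisson process. The proof expresses each gap as an average of residues of fractional linear transforms of $\xi'/\xi$, and determines the pair correlation of the poles of these transforms in Montgomery's range.
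\end{abstract}

\maketitle

\section{Introduction}

Let $\xi(s)=\frac12s(s-1)\pi^{-s/2}\Gamma(s/2)\zeta(s)$ and $\Xi(t)=\xi(\frac12+it)$. The Riemann Hypothesis (RH), which is in force everywhere below, says that $\Xi$ has only real zeros. List the positive ones as $\g_1\le\g_2\le\cdots$, with multiplicity. There are $N(T)\sim\frac1{2\pi}T\log T$ of them up to $T$, so the normalized gaps
\[
\delta_n=(\g_{n+1}-\g_n)\frac{\log\g_n}{2\pi}
\]
have mean $1$. Our subject is their second moment,
\[
M(T)=N(T)^{-1}\sum_{\g_n\le T}\delta_n^2 .
\]
Equally spaced zeros would give $M(T)\to1$, and a Poisson process would give $M(T)\to2$. The GUE conjecture predicts the limit $1.1799\ldots$; see \cite{O,B}.

\begin{theorem}\label{thm:main}
Assume RH. For all sufficiently large $T$ we have
\[
1.042<M(T)<1.3992 .
\]
\end{theorem}

Fujii \cite{F1} proved that every positive moment of the $\delta_n$ is bounded. In \cite{F2} he made the second moment explicit on RH, obtaining $M(T)\le9+o(1)$. We know of no substantially smaller bound in the literature, and in particular of none that decides whether the gaps vary less than those of a Poisson process. Theorem~\ref{thm:main} shows that they do. It excludes as a limiting gap density both $e^{-u}$ and the semi-Poisson density $4ue^{-2u}$, whose second moment is $3/2$. We do not prove the conjectured asymptotic formula, nor that $M(T)$ has a limit.

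The lower bound is a short deduction from Montgomery's pair correlation theorem \cite{M}. For the upper bound we extend his theorem to a family of weighted sequences. Put $L=\log T$, and for $0\le\theta<\pi$ let
\[
\Z_\theta=\Big\{t\in\mathbb R:\ \frac2L\,\frac{\Xi'}{\Xi}(t)=\cot\theta\Big\},
\]
where $\Z_0$ means the set of distinct zeros of $\Xi$. The weights are the values of
\begin{equation}\label{eq:w}
w(t)=\frac{\Xi'(t)^2+\frac14L^2\,\Xi(t)^2}{\Xi'(t)^2-\Xi(t)\Xi''(t)} .
\end{equation}
This function extends continuously to the real line, is positive, and equals $m$ at a zero of multiplicity $m$. For fixed $0<a<b$ define the form factor
\begin{equation}\label{eq:F}
F_\theta(\alpha,T)=\frac{2\sqrt{2\pi}}{(b-a)TL}\int_{aT}^{bT}
\Big|\sum_{\lambda\in\Z_\theta}w(\lambda)\,T^{i\alpha\lambda}e^{-(\lambda-\tau)^2}\Big|^2d\tau .
\end{equation}

\begin{theorem}\label{thm:F}
Assume RH, and let $k$ be an even continuous function on $[-1,1]$. As $T\to\infty$ we have, uniformly for $0\le\theta<\pi$,
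\[
\int_{-1}^1k(\alpha)F_\theta(\alpha,T)\,d\alpha
=k(0)+2\int_0^1k(\alpha)\Phi_\theta(\alpha)\,d\alpha+o(1),
\]
where
\[
\Phi_\theta(\alpha)=\sum_{j=1}^\infty\frac{j!}{(2j-1)!}\,(2\sin\theta)^{2j-2}\alpha^{2j-1}.
\]
\end{theorem}

We have $\Phi_0(\alpha)=\alpha$, so the case $\theta=0$ is Montgomery's theorem with a different smoothing. The case $\theta=\pi/2$ concerns the zeros of $\Xi'$. Their unweighted form factor, which is a different series, was found by Farmer and Gonek \cite{FG}.

We record two consequences.

\begin{corollary}\label{cor:dist}
Assume RH. For large $T$, the average over $0\le t\le T$ of the distance from $t$ to the nearest zero of $\Xi$ lies between $0.26$ and $0.35$ times $2\pi/\log T$.
\end{corollary}

\begin{corollary}\label{cor:deriv}
Assume RH. The upper bound of Theorem~\ref{thm:main} also holds for the gaps between zeros of $\Xi'$, and more generally of $\Xi'+c\,\Xi$ for any fixed real $c$.
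\end{corollary}

Section~\ref{sec:phase} explains how the weights control the gaps and where the ingredients come from. Section~\ref{sec:explicit} states an explicit formula for the sum in \eqref{eq:F}. From it we deduce Theorem~\ref{thm:F} in Section~\ref{sec:F}, and then Theorem~\ref{thm:main} and the corollaries in Section~\ref{sec:main}. The proofs of an arithmetic proposition and of the explicit formula are postponed to Sections~\ref{sec:arith} and~\ref{sec:proofexplicit}.

\section{Consecutive gaps and weighted zeros}\label{sec:phase}

\subsection{Earlier work}
Much of the work on gaps concerns their extreme values. Bondarenko and Heap \cite{BH} and Durkan and Pearce-Crump \cite{DP} recently proved that $\liminf\delta_n\le\frac12$, and \cite{DP} also gives $\limsup\delta_n>3.638$ on RH. For the frequency of small and large gaps see Lamzouri \cite{Lam} and Zhao \cite{Zh}. An upper bound for $M(T)$ is a different kind of statement, since it has to control all the long gaps at once.

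Pair correlation does not apply to $M(T)$ directly, because a sum over pairs of zeros cannot tell which pairs are consecutive. What it bounds efficiently is a diagonal, such as the sum of the squares of the multiplicities. We therefore turn gaps into multiplicities. Each gap contains one point of $\Z_\theta$ for every $\theta\in(0,\pi)$, and its normalized length turns out to be the average over $\theta$ of the weight of that point.

The tools for this are classical. Up to normalization, the measures with mass $w(\lambda)$ at $\lambda\in\Z_\theta$ are the Clark measures \cite{Cl} of an inner function, and \eqref{eq:average} below is an elementary case of Aleksandrov's disintegration formula \cite{A}. Lagarias \cite{Lag} observed that on RH the function $\xi+\xi'$ fits into de Branges's version of this theory. The geometric expansion in powers of $\zeta'/\zeta$ that we use to reach the primes goes back to Conrey and Ghosh \cite{CG}. It was applied to pair correlation by Farmer and Gonek \cite{FG}, from whom we also take the sums in Section~\ref{sec:arith}. Nonlinear analytic functions of $\xi$ are used to detect small gaps in \cite{BH,DP}.

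\subsection{The phase function}

\begin{lemma}\label{lem:phase}
There is a real-analytic increasing bijection $\phi:\mathbb R\to\mathbb R$ such that
\[
\cot\phi(t)=\frac2L\,\frac{\Xi'}{\Xi}(t),\qquad \phi'(t)=\frac{L}{2w(t)}>0 .
\]
We have $w=m$ at a zero of multiplicity $m$. If $t_1<t_2$ are consecutive points of some $\Z_\theta$, then
\begin{equation}\label{eq:gap}
(t_2-t_1)^2\le\frac{2\pi}L\int_{t_1}^{t_2}w(t)\,dt .
\end{equation}
For every measurable $h\ge0$,
\begin{equation}\label{eq:average}
\frac1\pi\int_0^\pi\sum_{\lambda\in\Z_\theta}w(\lambda)h(\lambda)\,d\theta
=\frac L{2\pi}\int_{-\infty}^\infty h(t)\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $X=(2/L)\Xi'/\Xi$. The Hadamard product gives
\[
X'(t)=-\frac2L\sum_\g\frac1{(t-\g)^2}<0,
\]
where $\g$ runs over all zeros of $\Xi$. Thus $X$ decreases from $+\infty$ to $-\infty$ between consecutive distinct zeros. There is therefore a continuous $\phi$ with $\cot\phi=X$ that increases by $\pi$ across each such interval. Away from the zeros,
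\[
\phi'=-\frac{X'}{1+X^2}=\frac L{2w}
\]
by \eqref{eq:w}. Near a zero $\g$ of multiplicity $m$, the function $\tan\phi=1/X$ is analytic and equals $L(t-\g)/(2m)+O((t-\g)^2)$. Hence $\phi$ is analytic at $\g$, and $w(\g)=m$.

Now $\Z_\theta=\{t:\phi(t)\equiv\theta \bmod\pi\}$, so $\phi(t_2)-\phi(t_1)=\pi$. Cauchy's inequality
\[
(t_2-t_1)^2\le\int_{t_1}^{t_2}\phi'(t)\,dt\int_{t_1}^{t_2}\frac{dt}{\phi'(t)}
\]
gives \eqref{eq:gap}. By a change of variable the left side of \eqref{eq:average} equals $\pi^{-1}\int w\,h\,\phi'\,dt$, which is the right side.
\end{proof}

\subsection{The distance to the conjecture}
The following remark is heuristic and is not used later. On RH at least $71.27\%$ of the zeros are known to be simple and at least $85.36\%$ distinct \cite{X}. These bounds allow one gap in seven to be $0$. If another gap in seven had length $2$ and all the rest had length $1$, the mean square would be $9/7=1.285\ldots$. This suggests that an upper bound close to $1.18$ will require better information about multiple zeros.

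\section{An explicit formula for the weighted zeros}\label{sec:explicit}

From now on $T$ is large and $aT\le\tau\le bT$. Implied constants may depend on $a$ and $b$, but never on $\theta$. Write $s=\sigma+it$ and
\[
f(s)=\frac2L\,\frac{\xi'}{\xi}(s),\qquad
U_\theta(z)=\frac{z\cos\theta-i\sin\theta}{\cos\theta-iz\sin\theta},\qquad
f_\theta(s)=U_\theta(f(s)).
\]
The function $\frac L2f_\theta$ plays the part for $\Z_\theta$ that $\xi'/\xi$ plays for the zeros of $\xi$.

\begin{lemma}\label{lem:ftheta}
The function $f_\theta$ is analytic with positive real part for $\sigma>\frac12$, and $f_\theta(1-\bar s)=-\overline{f_\theta(s)}$. The poles of $\frac L2f_\theta$ are the points $\frac12+i\lambda$ with $\lambda\in\Z_\theta$. They are simple, with residues $w(\lambda)$.
\end{lemma}

\begin{proof}
On RH we have $\Re\,\xi'/\xi(s)=\sum_\rho(\sigma-\frac12)|s-\rho|^{-2}>0$ for $\sigma>\frac12$. The denominator of $U_\theta(z)$ does not vanish when $\Re z>0$, and
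\begin{equation}\label{eq:ReU}
\Re U_\theta(z)=\frac{\Re z}{|\cos\theta-iz\sin\theta|^2}.
\end{equation}
This proves the first assertion. The symmetry follows from $f(1-\bar s)=-\overline{f(s)}$ and $U_\theta(-\bar z)=-\overline{U_\theta(z)}$. All poles therefore lie on the critical line. There $f(\frac12+it)=-i\cot\phi(t)$, so
\[
f_\theta(\tfrac12+it)=-i\cot(\phi(t)-\theta).
\]
As a function of $s$, this has a simple pole with residue $1/\phi'(\lambda)=2w(\lambda)/L$ at each $\frac12+i\lambda$ with $\lambda\in\Z_\theta$, and no others.
\end{proof}

Define $\Lambda_j$ by
\[
\Big(-\frac{\zeta'}{\zeta}(s)\Big)^j=\sum_{n=1}^\infty\frac{\Lambda_j(n)}{n^s}\qquad(\sigma>1),
\]
and put
\[
G(y)=\frac1{2\sqrt\pi}\,e^{-(\log y)^2/4},\qquad
P_j(x,\tau)=L^{1-j}\sum_{n=1}^\infty\frac{\Lambda_j(n)}{n^{1/2+i\tau}}\,G\Big(\frac xn\Big).
\]
Finally let
\[
\ell=\frac1L\log\frac{i\tau}{2\pi},\qquad q=\cos\theta-i\ell\sin\theta,\qquad
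c_j(\tau)=\frac{(-2i\sin\theta)^{j-1}}{q^{j+1}} .
\]
Since $\ell=1+O(1/L)$, we have $q=e^{-i\theta}+O(1/L)$. Hence
\begin{equation}\label{eq:cj}
|c_j(\tau)|\le3^j,\qquad
c_j(\tau)=(-2i\sin\theta)^{j-1}e^{i(j+1)\theta}+O_j(1/L).
\end{equation}

\begin{proposition}\label{prop:explicit}
Uniformly for $1\le x\le T$, $aT\le\tau\le bT$ and $0\le\theta<\pi$,
\begin{multline*}
\sum_{\lambda\in\Z_\theta}w(\lambda)\,x^{i(\lambda-\tau)}e^{-(\lambda-\tau)^2}\\
=L\,G(x)-\sum_{j=1}^\infty c_j(\tau)P_j(x,\tau)+O\big(x^{-3/4}+LT^{-1/4}\big).
\end{multline*}
All the series converge absolutely.
\end{proposition}

The proof is in Section~\ref{sec:proofexplicit}.

\section{Proof of Theorem~\ref{thm:F}}\label{sec:F}

We square the explicit formula and integrate. The arithmetic enters through
\[
R_{j,l}(y)=\sum_{\log n\le y}\frac{\Lambda_j(n)\Lambda_l(n)}n ,
\]
for which Section~\ref{sec:arith} supplies the following estimates.

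\begin{proposition}\label{prop:arith}
For $j,l\ge1$ and $y>0$,
\begin{equation}\label{eq:Rasym}
R_{j,l}(y)=\mathbf 1_{j=l}\,\frac{j!}{(2j)!}\,y^{2j}+O_{j,l}\big((1+y)^{j+l-1}\big).
\end{equation}
There is an absolute constant $B$ such that, for all $j\ge1$ and $y>0$,
\begin{equation}\label{eq:Rbound}
R_{j,j}(y)\le(By^2/j)^j .
\end{equation}
\end{proposition}

Since $F_\theta(\alpha,T)$ is even in $\alpha$, it is enough to integrate over $0\le\alpha\le1$. For functions $A_1,A_2$ of $(x,\tau)$ write
\[
\langle A_1,A_2\rangle_k=\frac{2\sqrt{2\pi}}{(b-a)TL}\int_0^1k(\alpha)\int_{aT}^{bT}
A_1(T^\alpha,\tau)\overline{A_2(T^\alpha,\tau)}\,d\tau\,d\alpha ,
\]
and let $\|\cdot\|$ be the norm belonging to $k=1$. Then $\langle A_1,A_2\rangle_k\ll_k\|A_1\|\,\|A_2\|$. The error term in Proposition~\ref{prop:explicit} has norm $O(1/L)$.

Note that
\[
\omega(u):=2\sqrt{2\pi}\,G(e^u)^2=\frac1{\sqrt{2\pi}}\,e^{-u^2/2},
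\]
and put
\[
W_k(y)=\int_0^Lk(u/L)\,\omega(u-y)\,du .
\]
With $z_+=\max(z,0)$ we have $W_k(y)\ll_k\exp(-(y-L)_+^2/2)$.

We use the mean value theorem of Montgomery and Vaughan \cite{MV} in the form
\begin{multline*}
\int_{aT}^{bT}\sum_nu_nn^{-i\tau}\,\overline{\sum_nv_nn^{-i\tau}}\,d\tau\\
=(b-a)T\sum_nu_n\bar v_n
+O\Big(\Big(\sum_nn|u_n|^2\sum_nn|v_n|^2\Big)^{1/2}\Big).
\end{multline*}
Together with Cauchy's inequality in $\alpha$, it gives
\begin{equation}\label{eq:PjPl}
\langle P_j,P_l\rangle_k=L^{-j-l}\int_0^\infty W_k(y)\,dR_{j,l}(y)+O_k\big((E_jE_l)^{1/2}\big)
\end{equation}
uniformly in $j$ and $l$, where
\[
E_j=L^{-2j}\int_0^\infty e^{y-L}\,W_1(y)\,dR_{j,j}(y).
\]

\subsection{The terms with $j$ large}
We have $(1+e^{y-L})W_1(y)\ll\exp(-(y-L)_+^2/4)$. By \eqref{eq:PjPl} and integration by parts,
\[
\|P_j\|^2\ll L^{-2j}\int_0^\infty R_{j,j}(L+z)\,\frac z2\,e^{-z^2/4}\,dz .
\]
Insert \eqref{eq:Rbound}, and use $(L+z)^{2j}\le4^j(L^{2j}+z^{2j})$ and
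\[
\int_0^\infty z^{2j}\,\frac z2\,e^{-z^2/4}\,dz=4^jj!\le(4j)^j .
\]
We obtain
\[
\|P_j\|^2\ll(4B/j)^j+(16B/L^2)^j
\]
uniformly in $j$. In view of \eqref{eq:cj}, it follows that for large $T$ and every $J\ge0$,
\begin{equation}\label{eq:tail}
\Big\|\sum_{j>J}c_jP_j\Big\|\le\sum_{j>J}3^j\|P_j\|\ll2^{-J}.
\end{equation}

\subsection{The terms with $j$ fixed}
By \eqref{eq:Rasym} we have $R_{j,j}(y+1)-R_{j,j}(y)\ll_j(1+y)^{2j-1}$. Since $e^{y-L}W_1(y)\ll e^{-|y-L|}$, this shows that $E_j\ll_j1/L$.

Again by \eqref{eq:Rasym}, the positive measures $L^{-j-l}\,dR_{j,l}(L\alpha)$ converge weakly on bounded intervals to
\[
\mathbf 1_{j=l}\,\frac{j!}{(2j-1)!}\,\alpha^{2j-1}\,d\alpha .
\]
The functions $W_k(L\alpha)$ are bounded, tend to $k(\alpha)$ uniformly on compact subsets of $(0,1)$, and are $O_k(\exp(-L^2(\alpha-1)^2/2))$ for $\alpha\ge1$. Therefore \eqref{eq:PjPl} yields
\[
\langle P_j,P_l\rangle_k=\mathbf 1_{j=l}\,\frac{j!}{(2j-1)!}\int_0^1k(\alpha)\alpha^{2j-1}\,d\alpha+o(1).
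\]

Let $P=\sum_jc_jP_j$. For $j\le J$ we may replace $c_j(\tau)$ by its main term in \eqref{eq:cj}, with an error of norm $O_J(1/L)$. The remaining terms are covered by \eqref{eq:tail}. Letting first $T$ and then $J$ tend to infinity, we find that
\begin{equation}\label{eq:PP}
\langle P,P\rangle_k=\int_0^1k(\alpha)\Phi_\theta(\alpha)\,d\alpha+o(1).
\end{equation}
This is uniform in $\theta$, because the $P_j$ do not depend on $\theta$.

\subsection{The contribution of $\alpha=0$}
For $A=L\,G(x)$ we have
\[
\langle A,A\rangle_k=L\int_0^1k(\alpha)\,\omega(\alpha L)\,d\alpha=\tfrac12k(0)+o(1).
\]
Fix a small $\eta>0$. The part of $A$ with $\alpha>\eta$ has norm $o(1)$. The part of $P$ with $\alpha\le\eta$ has norm $O(\eta)+o(1)$, by \eqref{eq:PP} applied to a continuous cutoff. Hence $\langle A,P\rangle_k=o(1)$. Combining these results with Proposition~\ref{prop:explicit}, we get
\[
\int_0^1k(\alpha)F_\theta(\alpha,T)\,d\alpha
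=\tfrac12k(0)+\int_0^1k(\alpha)\Phi_\theta(\alpha)\,d\alpha+o(1),
\]
and the theorem follows. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $v$ be real and continuous on $[0,1]$, and zero elsewhere. Put
\[
k(\alpha)=\int v(y)v(y+\alpha)\,dy,\qquad
K(u)=\int_{-1}^1k(\alpha)e^{2\pi i\alpha u}\,d\alpha
=\Big|\int_0^1v(y)e^{2\pi iuy}\,dy\Big|^2 .
\]
Fix a small $\eta>0$ and take $a=1-\eta$, $b=2+\eta$. Opening the square in \eqref{eq:F} gives
\begin{multline}\label{eq:pairs}
\int_{-1}^1k(\alpha)F_\theta(\alpha,T)\,d\alpha\\
=\frac{2\pi}{(1+2\eta)TL}\sum_{\lambda,\lambda'\in\Z_\theta}
w(\lambda)w(\lambda')\,K\Big(\frac{(\lambda-\lambda')L}{2\pi}\Big)\,\Omega(\lambda,\lambda'),
\end{multline}
where
\[
\Omega(\lambda,\lambda')=\sqrt{\frac2\pi}\int_{aT}^{bT}e^{-(\lambda-\tau)^2-(\lambda'-\tau)^2}\,d\tau .
\]
Every term in \eqref{eq:pairs} is nonnegative. Also $\Omega(\lambda,\lambda')=1+o(1)$ when $\lambda,\lambda'\in[T-1,2T+1]$ and $\lambda-\lambda'=o(1)$. We shall use Littlewood's theorem that $\g_{n+1}-\g_n\to0$ \cite[Theorem~9.12]{T}.

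\subsection{The upper bound}
Suppose that $\int v=1$, so that $K(0)=1$. In \eqref{eq:pairs} keep only the terms with $\lambda=\lambda'\in[T-1,2T+1]$. By Theorem~\ref{thm:F},
\[
\frac{2\pi}{(1+2\eta)TL}\sum_{\substack{\lambda\in\Z_\theta\\ T-1\le\lambda\le2T+1}}w(\lambda)^2
\le k(0)+2\int_0^1k(\alpha)\Phi_\theta(\alpha)\,d\alpha+o(1)
\]
uniformly in $\theta$. Now average over $\theta$. On the left we use \eqref{eq:average}, with $h$ equal to $w$ on $[T-1,2T+1]$ and to zero elsewhere. On the right we use
\[
\frac1\pi\int_0^\pi(2\sin\theta)^{2j-2}\,d\theta=\binom{2j-2}{j-1}.
\]
As $\eta$ is arbitrary, we conclude that
\begin{equation}\label{eq:meanw}
\int_{T-1}^{2T+1}w(t)\,dt\le(C+o(1))\,T,\qquad C=k(0)+\sum_{j=1}^\infty b_jm_j,
\end{equation}
where
\[
b_j=\frac{j}{(2j-1)\,(j-1)!},\qquad m_j=2\int_0^1k(\alpha)\alpha^{2j-1}\,d\alpha .
\]

The choice $v=1$ gives $C=1+\frac12\int_0^1(1-y^2)e^{y^2}dy=1.417\ldots$. As in the Montgomery--Taylor refinement for simple zeros \cite{M2}, a concave $v$ does better. We take
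\[
v(y)=\tfrac7{10}+\tfrac95\,y(1-y).
\]
Then, exactly,
\[
k(\alpha)=1.018-0.49\,\alpha-1.8\,\alpha^2+1.38\,\alpha^3-0.108\,\alpha^5\qquad(0\le\alpha\le1),
\]
and so
\[
m_j=2\Big(\frac{1.018}{2j}-\frac{0.49}{2j+1}-\frac{1.8}{2j+2}+\frac{1.38}{2j+3}-\frac{0.108}{2j+5}\Big).
\]
The first five terms of the series, rounded up, are as follows.
\[
\begin{array}{c|ccccc}
j&1&2&3&4&5\\ \hline
b_j&1&2/3&3/10&2/21&5/216\\
b_jm_j&0.31248&0.05553&0.01091&0.00190&0.00029
\end{array}
\]
Since $k\ge0$, the $m_j$ decrease, and $m_6<0.009$. Moreover
\[
\sum_{j\ge6}b_j\le\frac6{11}\sum_{r\ge5}\frac1{r!}<0.0055 .
\]
The terms with $j\ge6$ thus contribute less than $0.00005$, and $C<1.39916$.

Apply \eqref{eq:gap} with $\theta=0$ to each nonzero gap. By \eqref{eq:meanw},
\begin{equation}\label{eq:upper}
\sum_{T<\g_n\le2T}(\g_{n+1}-\g_n)^2\le(C+o(1))\frac{2\pi T}L .
\end{equation}
Hence $\sum_{T<\g_n\le2T}\delta_n^2\le(C+o(1))(N(2T)-N(T))$. Summing over dyadic intervals gives $\limsup M(T)\le C<1.3992$.

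\subsection{The lower bound}
Take $v(y)=2\sin2\pi y$. Then $k(0)=2$ and
\[
K(u)=\Big(\frac{2\sin\pi u}{\pi(u^2-1)}\Big)^2 .
\]
The primitive $V(y)=(1-\cos2\pi y)/\pi$ of $v$ vanishes at $0$ and $1$, so
\[
2\int_0^1\alpha k(\alpha)\,d\alpha=\iint|y-y'|\,v(y)v(y')\,dy\,dy'
=-2\int_0^1V(y)^2\,dy=-\frac3{\pi^2}.
\]
When $\theta=0$, the sum in \eqref{eq:pairs} runs over ordered pairs of zeros counted with multiplicity. Keep only the pairs with indices $(n,n+1)$ and $(n+1,n)$, where $T<\g_n\le2T$. Writing $d_n=(\g_{n+1}-\g_n)L/2\pi$, we obtain from Theorem~\ref{thm:F}
\begin{equation}\label{eq:Ksum}
\sum_{T<\g_n\le2T}K(d_n)\le\Big(1-\frac3{2\pi^2}+o(1)\Big)\frac{TL}{2\pi}.
\end{equation}

We claim that
\begin{equation}\label{eq:parabola}
K(1+z)=\Big(\frac{\sin\pi z}{\pi z}\Big)^2\Big(1+\frac z2\Big)^{-2}\ge1-z-\frac{18}5z^2\qquad(z\ge-1).
\end{equation}
For $z\ge0$ this follows from $1-z\le(1+z/2)^{-2}\le1$ and $0\le1-(\sin\pi z/\pi z)^2\le\pi^2z^2/3$. For $z\le-0.7$ the right side is negative. If $z=-y$ with $0<y<0.7$, then $\sin\pi y/\pi y\ge1-1.65y^2>0$, and
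\[
(1-1.65y^2)^2-\Big(1-\frac y2\Big)^2(1+y-3.6y^2)=y^2\,(1.05-3.85y+3.6225y^2).
\]
The last quadratic has negative discriminant, which proves \eqref{eq:parabola}.

Both the number of terms in \eqref{eq:Ksum} and the sum of the $d_n$ are asymptotic to $TL/2\pi$. Thus \eqref{eq:Ksum} and \eqref{eq:parabola} give $\sum(d_n-1)^2\ge(5/(12\pi^2)+o(1))\,TL/2\pi$, that is,
\begin{equation}\label{eq:lower}
\sum_{T<\g_n\le2T}(\g_{n+1}-\g_n)^2\ge\Big(1+\frac5{12\pi^2}+o(1)\Big)\frac{2\pi T}L .
\end{equation}
Since $5/(12\pi^2)>0.0422$, summation over dyadic intervals finishes the proof of Theorem~\ref{thm:main}. \qed

\subsection{The corollaries}
The integral over $[\g_n,\g_{n+1}]$ of the distance to the nearest zero is $\frac14(\g_{n+1}-\g_n)^2$. Corollary~\ref{cor:dist} therefore follows from \eqref{eq:upper} and \eqref{eq:lower}.

For Corollary~\ref{cor:deriv}, choose $\theta$ with $\cot\theta=-2c/L$. Since $\Re f\ne0$ off the critical line, the zeros of $\Xi'+c\,\Xi$ are real. They are the points of $\Z_\theta$, which are simple zeros, together with a zero of order $m-1$ at each zero of $\Xi$ of order $m$. So there are $N(T)+O(\log T)$ of them in $[0,T]$. The zeros of the second kind only subdivide gaps of $\Z_\theta$, which decreases the sum of squares. Hence \eqref{eq:gap} and \eqref{eq:meanw} give the analogue of \eqref{eq:upper}, and we conclude as before. \qed

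\section{Proof of Proposition~\ref{prop:arith}}\label{sec:arith}

Farmer and Gonek \cite[Theorem~6.4]{FG} proved that, for fixed $j\ge1$ and $x\ge2$,
\[
\sum_{n\le x}\Lambda_j(n)^2=\frac{j!}{(2j-1)!}\,x(\log x)^{2j-1}+O\big(x(\log x)^{2j-2}\big),
\]
and that for fixed $j>l\ge1$,
\[
\sum_{n\le x}\Lambda_j(n)\Lambda_l(n)\ll x(\log x)^{j+l-2}.
\]
Partial summation gives \eqref{eq:Rasym}.

For \eqref{eq:Rbound} we need uniformity in $j$. Induction from $\sum_{d\mid n}\Lambda(d)=\log n$ shows that $\Lambda_j(n)\le(\log n)^j$. Also $-\zeta'/\zeta(1+\eta)\le B_0/\eta$ for all $\eta>0$, with $B_0$ absolute. Hence
\[
R_{j,j}(y)\le y^je^{\eta y}\sum_{n=1}^\infty\frac{\Lambda_j(n)}{n^{1+\eta}}
\le y^je^{\eta y}\Big(\frac{B_0}\eta\Big)^j .
\]
Taking $\eta=j/y$ proves \eqref{eq:Rbound} with $B=eB_0$. \qed

\section{Proof of the explicit formula}\label{sec:proofexplicit}

Put $s_0=\frac12+i\tau$ and $H(s)=x^{s-s_0}e^{(s-s_0)^2}$. The left side of Proposition~\ref{prop:explicit} is $\sum_\lambda w(\lambda)H(\frac12+i\lambda)$. On any vertical line,
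\begin{equation}\label{eq:mellin}
\frac1{2\pi i}\int n^{-s}H(s)\,ds=n^{-s_0}\,G(x/n).
\end{equation}

\subsection{The sum over poles}
Write $z=s-\frac12$. By Lemma~\ref{lem:ftheta} and the Herglotz representation of functions with positive real part, $\sum_\lambda w(\lambda)/(1+\lambda^2)$ converges and
\[
\frac L2f_\theta(s)=\beta_0+\beta_1z+\sum_{\lambda\in\Z_\theta}w(\lambda)
\Big(\frac1{z-i\lambda}-\frac{i\lambda}{1+\lambda^2}\Big)
\]
for some constants $\beta_0,\beta_1$. By analytic continuation this holds on both sides of the critical line. When $\Re z=\pm\frac34$, the bracket equals
\[
\frac{1-i\lambda z}{(z-i\lambda)(1+\lambda^2)}\ll\frac{1+|z|^2}{1+\lambda^2}.
\]
We may therefore integrate against $H$ term by term, and the residue theorem gives
\begin{equation}\label{eq:contour}
\sum_{\lambda\in\Z_\theta}w(\lambda)H(\tfrac12+i\lambda)
=\frac1{2\pi i}\Big(\int_{(5/4)}-\int_{(-1/4)}\Big)\frac L2f_\theta(s)H(s)\,ds .
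\end{equation}

We next bound $f_\theta$ uniformly in $\theta$. The numerator of $U_\theta(z)$ has modulus at most $(1+|z|^2)^{1/2}$. So \eqref{eq:ReU} gives $\Re U_\theta(z)\ge|U_\theta(z)|^2\,\Re z/(1+|z|^2)$ for $\Re z>0$, and hence
\[
|U_\theta(z)|\le\frac{1+|z|^2}{\Re z}.
\]
On $\sigma=\frac54$ we have $f(s)\ll\log(2+|t|)$, while the contribution of a single zero shows that $\Re f(s)\gg L^{-1}(2+|t|)^{-2}$. It follows that $f_\theta(s)\ll L(2+|t|)^3$ on this line, and by symmetry on $\sigma=-\frac14$. Because of the Gaussian factor in $H$, the parts of the integrals in \eqref{eq:contour} with $|t-\tau|>L$ are $O(1/T)$.

\subsection{The line $\sigma=5/4$}
Let $D=-\zeta'/\zeta$, which is bounded on this line. Stirling's formula gives
\[
\frac{\xi'}{\xi}(s)=\frac12\log\frac s{2\pi}-D(s)+O\Big(\frac1{|s|}\Big).
\]
For $|t-\tau|\le L$ we therefore have
\[
f(s)=\ell-\frac2LD(s)+O\Big(\frac1T\Big).
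\]
The derivative of $U_\theta$ is bounded near $1$, uniformly in $\theta$. Since $U_\theta$ has determinant $1$,
\[
U_\theta(\ell+u)-U_\theta(\ell)=\frac u{q\,(q-iu\sin\theta)}
=\sum_{j=1}^\infty\frac{(i\sin\theta)^{j-1}u^j}{q^{j+1}}
\]
for $|u|\le\frac12$. Taking $u=-2D(s)/L$, we find that
\begin{equation}\label{eq:series}
\frac L2f_\theta(s)=\frac L2U_\theta(\ell)-\sum_{j=1}^\infty c_j(\tau)L^{1-j}D(s)^j+O\Big(\frac LT\Big).
\end{equation}

The error term contributes $O(Lx^{3/4}/T)=O(LT^{-1/4})$ to \eqref{eq:contour}. The other terms on the right of \eqref{eq:series} form a Dirichlet series that converges absolutely on the whole line, where it is $O(L)$. We may thus restore the range $|t-\tau|>L$, at a cost of $O(1/T)$, and integrate term by term using \eqref{eq:mellin}. Since $U_\theta(1)=1$, we have $\frac L2U_\theta(\ell)=\frac L2+O(1)$. Also $G(x)\ll x^{-3/4}$. This line therefore contributes
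\[
\frac L2\,G(x)-\sum_{j=1}^\infty c_j(\tau)P_j(x,\tau)+O\big(x^{-3/4}+LT^{-1/4}\big).
\]

\subsection{The line $\sigma=-1/4$}
By \eqref{eq:series} and the symmetry in Lemma~\ref{lem:ftheta}, here $\frac L2f_\theta(s)=-\frac L2+O(1)$ for $|t-\tau|\le L$. Moreover $H(s)\ll x^{-3/4}e^{-(t-\tau)^2}$. Using \eqref{eq:mellin} with $n=1$, and taking account of the sign in \eqref{eq:contour}, we see that this line contributes
\[
\frac L2\,G(x)+O\big(x^{-3/4}\big).
\]
Adding the two contributions proves Proposition~\ref{prop:explicit}. \qed

\end{document}
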